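\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\J}{{\bf J}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\perf}{\mathsf{perf}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\curv}{\mathrm{curv}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\can}{\mathrm{can}}
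\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Jacobians over Dedekind rings]{Jacobians of noncommutative motives over Dedekind rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jacobian functor of Marcolli and Tabuada is defined over fields of characteristic zero and takes values in abelian varieties up to isogeny. We refine it to an additive functor from integral noncommutative Chow motives over any field or Dedekind ring, of any characteristic, to abelian schemes. We compute its first homology without assuming any conjecture, and over perfect fields we equip it with an Abel--Jacobi map. The main step is a good reduction theorem valid for all smooth proper dg categories. It follows that Jacobians of noncommutative motives vanish over $\bbZ$ and satisfy Shafarevich finiteness.
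\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Jacobians}
Let $k$ be a field of characteristic zero. Marcolli and Tabuada \cite{MT} attached to every noncommutative Chow motive $N$ over $k$ an abelian variety up to isogeny $\J^{MT}(N)$. It is the largest direct summand of the numerical motive of $N$ which is the $h^1$ of an abelian variety. Their main theorem \cite[Thm.~1.3]{MT} has three parts. The construction is a $\bbQ$-linear functor. The first de Rham cohomology of $\J^{MT}(N)$ embeds in the part of the odd periodic cyclic homology of $N$ generated by curves. This embedding is onto if the noncommutative standard conjecture $D_{NC}(\perf(T)\otimes N)$ holds for every curve $T$. They also identified $\J^{MT}(\perf(X))$ with the product of the algebraic intermediate Jacobians of $X$, assuming that certain intersection pairings are non-degenerate \cite[Thm.~1.7]{MT}.

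Bernardara and Tabuada \cite{BT} used this functor to compare polarized intermediate Jacobians, under further hypotheses. Perry \cite{Perry} attached a complex torus, and not only an isogeny class, to every admissible subcategory of $\perf(X)$ with $X$ smooth and proper over $\bbC$. Tabuada \cite{TabP} proved that noncommutative numerical motives are semi-simple in positive characteristic, so the definition up to isogeny can be repeated there. For intermediate Jacobians of varieties over non-closed fields, see \cite{ACV,BW}.

\subsection*{Motivating question}
The Jacobian of a curve is more than an isogeny class. It exists in every characteristic, it receives an Abel--Jacobi map, and it is an abelian scheme when the curve extends smoothly over a ring.

\smallskip
{\it Question: Do these properties hold for the Jacobians of arbitrary smooth proper dg categories?}

\subsection*{Statement of results}
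Given a commutative ring $R$, write $\NChow(R)$ for the category of noncommutative Chow motives with integral coefficients and $\Ab(R)$ for the category of abelian schemes. Over a field $k$, let $H^\pm$ be periodic cyclic homology in characteristic zero, and topological periodic cyclic homology with $p$ inverted in characteristic $p$. Correspondingly, let $H_1(A)$ be the first de Rham, resp.\ crystalline, homology of an abelian variety $A$; see \S\ref{sub:real}. For $N\in\NChow(k)$ put
\begin{equation}\label{eq:curv}
H^-_{\curv}(N):=\sum_{T,\Gamma}\im\big(H^-(\Gamma)\colon H^-(\perf(T))\to H^-(N)\big)\,,
\end{equation}
where $T$ runs over the smooth projective curves and $\Gamma$ over the morphisms $\perf(T)\to N$. Our first main result answers the above question.

\begin{theorem}\label{thm:main}
Let $R$ be a field or a Dedekind domain, of any characteristic, and let $k$ be its fraction field.
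\begin{itemize}
\item[(i)] There is an additive functor
$$\J\colon\NChow(R)\too\Ab(R)\,.$$
The generic fibre of $\J(N)$ is $\J(N_k)$, and $\J(\perf(T))$ is the Jacobian of $T$ for every smooth projective curve $T$ over $k$. When $k$ has characteristic zero, the induced functor $\NChow(k)_\bbQ\to\Ab(k)_\bbQ$ is isomorphic to $\J^{MT}$.
\item[(ii)] For $N\in\NChow(k)$ there is a natural surjection
$$q_N\colon H^-_{\curv}(N)\too H_1(\J(N))$$
with kernel $H^-_{\curv}(N)\cap H^-_{\curv}(N^\vee)^\perp$. Moreover, there is a morphism $\Gamma_N$ from a curve to $N$ such that $q_N$ maps $\im H^-(\Gamma_N)$ isomorphically onto $H_1(\J(N))$.
\item[(iii)] The map $q_N$ is invertible if and only if $H^-(\Gamma)=0$ for every numerically trivial morphism $\Gamma$ from a curve to $N$. This holds if $D_{NC}(\perf(T)\otimes N)$ holds for all curves $T$. Conversely, if $q_{N\otimes\perf(E)}$ is invertible for one elliptic curve $E$, then $D_{NC}(N)$ holds.
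\item[(iv)] When $k$ is perfect, there is a natural, Galois-equivariant, surjective and regular homomorphism
$$AJ\colon K_0(N_{\bar k})_{\alg}\too\J(N)(\bar k)$$
on algebraically trivial classes. Its kernel consists of the classes killed by all morphisms from $N_{\bar k}$ to curves over $\bar k$.
\end{itemize}
\end{theorem}

The substantial point is item (i) when $R$ is not a field: the Jacobian has good reduction wherever the category does (Theorem~\ref{thm:good}). For a smooth proper $R$-scheme this follows from smooth proper base change in $\ell$-adic cohomology. That tool is not available for an arbitrary smooth proper dg category. Nor can one simply extend the relevant $K_0$-classes from $k$ to $R$, since the obstruction lies in a negative $K$-group and the auxiliary curves may have bad reduction. We use topological cyclic homology at the residue characteristic instead.

\begin{corollary}\label{cor:main}
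\begin{itemize}
\item[(i)] Let $R$ be a discrete valuation ring with fraction field $k$, and $X$ a smooth projective $k$-scheme. If $\perf(X)$ is a semi-orthogonal component of the generic fibre of a smooth proper dg $R$-category, then $\Pic^0(X)_{\mathrm{red}}$ has good reduction. In particular, an abelian variety $A$ has good reduction if and only if $\perf(A)$ is the generic fibre of a smooth proper dg $R$-category.
\item[(ii)] We have $\J(N)=0$ for every $N\in\NChow(\bbZ)$.
\item[(iii)] Let $R$ be a ring of $S$-integers in a number field $k$, with $S$ finite, and let $n\geq0$. The abelian schemes $\J(N)$, with $N\in\NChow(R)$ and $\dim H^-(N_k)\leq n$, fall into finitely many isomorphism classes.
\end{itemize}
\end{corollary}

Now let $k\subseteq\bbC$ be algebraically closed and $X$ a smooth projective $k$-scheme of dimension $d$. As in \cite[\S5]{MT}, let $NH^{2i+1}(X)\subseteq H^{2i+1}(X(\bbC),\bbQ)$ be the span of the images of the groups $H^1(T(\bbC),\bbQ)$, with $T$ a curve, under algebraic correspondences. This Hodge structure is the rational homology of the algebraic intermediate Jacobian $J^a_i(X)$; see \cite{Vial}. Let $K_i\subseteq J^a_i(X)$ be the abelian subvariety corresponding to the left kernel of the intersection pairing
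\begin{equation}\label{eq:pairing}
NH^{2i+1}(X)\times NH^{2d-2i-1}(X)\too\bbQ\,,\qquad 0\leq i\leq d-1\,.
\end{equation}
Our second main result needs no hypothesis on these pairings.

\begin{theorem}\label{thm:main2}
Over $\bbC$, the abelian variety $\J(\perf(X))$ is isogenous to $\prod_{i=0}^{d-1}J^a_i(X)/K_i$. Hence it is isogenous to $\prod_iJ^a_i(X)$ if and only if all the pairings \eqref{eq:pairing} are non-degenerate.
\end{theorem}

Two points remain unsettled here. By Theorem~\ref{thm:main}(iii), $q_N$ is invertible for all $N$ exactly when $D_{NC}$ holds for all $N$, and we do not decide that conjecture. Over bases of dimension at least two we obtain abelian schemes only in the cases of Remark~\ref{rk:higher}.

The construction of \S\ref{sec:key} adapts the incidence equivalence of Griffiths and H.~Saito \cite{Saito}. In mixed characteristic, the closest earlier work is due to Matsumoto \cite{Matsumoto}. He attached Breuil--Kisin modules and crystalline representations to smooth proper categories, and compared them with $K(1)$-local $K$-theory when the generic fibre has a geometric realization; see also \cite{Periods} for related work. Lemma~\ref{lem:finite} and Proposition~\ref{prop:period} follow the same ideas. We need no geometric realization, because our argument only uses a multiplicative comparison map and not its invertibility.

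\section{Preliminaries}
A {\em curve} over a field $k$ is a smooth projective $k$-scheme of pure dimension one, possibly disconnected. The category $\Ab(k)_\bbQ$ of abelian varieties up to isogeny is semi-simple.

\subsection{Noncommutative motives}\label{sub:NC}
Our reference is \cite{Book}. The category $\NChow(R)$ is the idempotent completion of the category of smooth proper dg $R$-categories with morphism groups $K_0(\cA^\op\otimes^{\bf L}_R\cB)$. Every object is a summand of a smooth proper dg algebra. The category is additive and rigid, with $\cA^\vee=\cA^\op$. Additive invariants factor through it, and semi-orthogonal components give direct summands. We put $K_0(N):=\Hom({\bf 1},N)$.

Let $X$ and $X'$ be smooth and projective over a field. The motive $\perf(X)$ is self-dual for the pairing $R\Gamma(X,-\otimes-)$. Riemann--Roch gives an identification
\begin{equation}\label{eq:GRR}
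\Hom(\perf(X),\perf(X'))_\bbQ\simeq\textstyle\bigoplus_jCH^j(X\times X')_\bbQ\,,
\end{equation}
compatible with composition and with pull-back functors \cite[\S4.2]{Book}.

A morphism $\Gamma\colon M\to N$ over a field is {\em numerically trivial} if $\tr(\Delta\Gamma)=0$ for all $\Delta\colon N\to M$. These morphisms form a $\otimes$-ideal.

\subsection{Curves}\label{sub:curves}
Let $J(T):=\Pic^0_{T/k}$. We identify $J(T)(\bar k)$ with the classes in $K_0(T_{\bar k})$ of rank and degree zero on each component. A morphism $u\colon\perf(T)\to\perf(T')$ is a class in $K_0(T\times T')$. The line bundle $\det(u)$ defines a homomorphism $J(u)\colon J(T)\to J(T')$, which on $\bar k$-points is the action of $u$ on $K_0$. Hence $J$ is an additive functor on the full subcategory of $\NChow(k)$ formed by the curves.

\subsection{Realizations}\label{sub:real}
In characteristic zero, let $H^\pm:=HP^\pm$ and let $H^\ast$ be de Rham cohomology. In characteristic $p$, let $H^\pm:=TP_\pm[1/p]$ and let $H^\ast$ be rational crystalline cohomology, both computed over the perfect closure of $k$. In both cases $H^\pm$ is a $\otimes$-functor from $\NChow(k)_\bbQ$ to finite dimensional super vector spaces; see \cite[Thm.~7.2]{Galois} and \cite[\S2]{TabP}. The conjecture $D_{NC}(N)$ asserts that $H^\pm$ kills the numerically trivial morphisms ${\bf 1}\to N$.

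For $X$ smooth and projective, $H^+(\perf(X))$ and $H^-(\perf(X))$ have finite filtrations, natural for pull-backs, whose graded pieces are the even and the odd cohomology groups of $X$. The first quotient of $H^-(\perf(X))$ is $H^1(X)$. In characteristic $p$ we use the filtration of \cite[Thm.~1.12]{BMS2}, whose spectral sequence degenerates rationally; see \cite[\S2]{TabP}. We put $H_1(A):=H^1(A^\vee)$. This is a covariant exact functor on $\Ab(k)_\bbQ$, and $\dim H_1(A)=2\dim A$.

\begin{lemma}\label{lem:curves}
For every curve $T$ we have $H^-(\perf(T))=H_1(J(T))$, and $H^-(u)=H_1(J(u))$ for every morphism $u$ between curves. Every $f\in\Hom(J(T),J(T'))_\bbQ$ equals $J(\tilde f)$ for some $\tilde f\in\Hom(\perf(T),\perf(T'))_\bbQ$ with $H^+(\tilde f)=0$.
\end{lemma}
\begin{proof}
By \cite{DM} and \eqref{eq:GRR}, $\perf(A^\vee)$ has a rational summand $h(A)$, functorial in $A$, on which $[n]^\ast$ acts by $n$; on the other summands it acts by other powers of $n$. Taking eigenspaces gives $H^+(h(A))=0$ and a natural isomorphism $H^-(h(A))\simeq H_1(A)$. By \cite[\S\S3--4]{Scholl}, $\perf(T)$ is rationally the sum of $h(J(T))$ and two copies of $\perf(\pi_0(T))$. Take $\tilde f:=h(f)$, extended by zero.

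Decompose $u$ according to \eqref{eq:GRR}. Its divisorial part induces $h(J(u))$ on the summand $h(J(T))$. Over the perfect closure of $k$, its other two parts factor through finite \'etale schemes, on which $H^-$ vanishes.
\end{proof}

\section{A key construction}\label{sec:key}
In this section $k$ is an arbitrary field and $N\in\NChow(k)$. The letters $\Gamma$ and $\Delta$ denote morphisms $\Gamma\colon\perf(T)\to N$ and $\Delta\colon N\to\perf(T')$, with $T$ and $T'$ curves. By taking disjoint unions of curves, finitely many $\Gamma$ can be combined into one, and likewise for $\Delta$.

\begin{proposition}\label{prop:key}
The functor $J$ on curves extends to an additive functor $\J\colon\NChow(k)\to\Ab(k)$ with the following property: for every $N$ there are $\Gamma_0$ and $\Delta_0$ such that $\J(\Gamma_0)$ is surjective and $\J(\Delta_0)$ is a closed immersion.
\end{proposition}
\begin{proof}
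By Lemma~\ref{lem:curves},
$$2\dim\im J(\Delta\Gamma)=\operatorname{rank}H^-(\Delta\Gamma)\leq\dim H^-(N)\,.$$
Let $g$ be the maximum of $\dim\im J(\Delta\Gamma)$. Choose $\Gamma_0\colon\perf(T_0)\to N$ for which it is attained. The closed subschemes $\Ker J(\Delta\Gamma_0)$ of $J(T_0)$ are stable under finite intersections. By noetherianity there is a smallest one, say for $\Delta_0\colon N\to\perf(T_0')$. Define
$$\J(N):=\im J(\Delta_0\Gamma_0)\subseteq J(T_0')\,.$$
This abelian variety has dimension $g$.

For any $\Gamma$, the image of $J(\Delta_0\Gamma)$ lies in $\J(N)$, since otherwise combining $\Gamma_0$ and $\Gamma$ would contradict the maximality of $g$. We get a homomorphism $a_\Gamma\colon J(T)\to\J(N)$, additive in $\Gamma$. For any $\Delta$, the choice of $\Delta_0$ shows that $J(\Delta\Gamma_0)=b_\Delta a_{\Gamma_0}$ for a unique $b_\Delta\colon\J(N)\to J(T')$. We claim that
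\begin{equation}\label{eq:ab}
b_\Delta\,a_\Gamma=J(\Delta\Gamma)\qquad\text{for all }\Gamma\text{ and }\Delta\,.
\end{equation}
Combine $\Gamma_0$ with $\Gamma$, and $\Delta_0$ with $\Delta$. The image of the resulting homomorphism $J(T_0)\times J(T)\to J(T_0')\times J(T')$ has dimension at most $g$ and contains the graph of $b_\Delta$. Hence it equals this graph, which proves \eqref{eq:ab}.

Let $f\colon N\to N'$, and let $\Delta_0'$ be the morphism chosen for $N'$. By \eqref{eq:ab} we have $b_{\Delta_0'f}\,a_{\Gamma_0}=b_{\Delta_0'}\,a_{f\Gamma_0}$. Since $a_{\Gamma_0}$ is surjective and $b_{\Delta'_0}$ is a closed immersion, there is a unique $\J(f)$ with $b_{\Delta_0'f}=b_{\Delta_0'}\J(f)$. Using \eqref{eq:ab} again, we find $\J(f)a_\Gamma=a_{f\Gamma}$ for every $\Gamma$. This identity characterizes $\J(f)$, so $\J$ is an additive functor. For $N=\perf(T)$ the homomorphisms $a_{\id}$ and $b_{\id}$ are mutually inverse. Under this identification $\J(\Gamma)=a_\Gamma$ and $\J(\Delta)=b_\Delta$.
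\end{proof}

\begin{lemma}\label{lem:unique}
Let $F\colon\NChow(k)\to\Ab(k)_\bbQ$ be an additive functor which extends $J$. Suppose that for every $N$ some $F(\Gamma)$ is an epimorphism and some $F(\Delta)$ is a monomorphism. Then $F$ is isomorphic to $\J$ as a functor to $\Ab(k)_\bbQ$.
\end{lemma}
\begin{proof}
Choose $\Gamma$ and $\Delta$ which work for both $F$ and $\J$. Then $F(N)$ and $\J(N)$ both identify with $\im J(\Delta\Gamma)$. Let $\theta_N\colon F(N)\to\J(N)$ be the resulting isomorphism. Composing with $\J(\Delta)$ shows that $\theta_NF(\Gamma')=\J(\Gamma')$ for every $\Gamma'$. Hence $\theta_N$ is natural in $N$.
\end{proof}

\section{Good reduction}\label{sec:good}
This section is devoted to the following result.

\begin{theorem}\label{thm:good}
Let $R$ be a discrete valuation ring with fraction field $k$ and residue field $\kappa$, and let $\cA$ be a smooth proper dg $R$-algebra. Let $T$ and $T'$ be curves over $k$, and let
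$$\perf(T)\stackrel{\Gamma}{\too}\cA_k\stackrel{\Delta}{\too}\perf(T')$$
be morphisms in $\NChow(k)$. Then the abelian variety $A:=\im J(\Delta\Gamma)$ has good reduction.
\end{theorem}

We use two criteria. For $\ell$ invertible in $R$, the variety $A$ has good reduction if and only if inertia acts trivially on $T_\ell A$ \cite[\S7.4, Thm.~5]{BLR}. For $R$ complete and $\kappa$ of characteristic $p$, it has good reduction if $A[p^\infty]$ is isogenous to the generic fibre of a $p$-divisible group over $R$; see \cite[Exp.~IX, \S5]{SGA7} and \cite[2.5]{dJ98}.

\subsection*{Reduction to an algebraically closed residue field}
\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem~\ref{thm:good} when $R$ is complete and $\kappa$ is algebraically closed.
\end{lemma}
\begin{proof}
The hypotheses are stable under extensions of discrete valuation rings. So it is enough to show that bad reduction persists over some such extension which is complete with algebraically closed residue field.

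Suppose that inertia acts non-trivially on $A[\ell^n]$. Replace $R$ by the completion of its strict henselization. Then replace $k$ by a suitable subfield of $L:=k(A[\ell^n])$, so that $L/k$ has prime degree. Let $\pi$ be a uniformizer of $R$. Since $R$ is complete and $\kappa$ is separably closed, there are two possibilities. Either $L$ is defined by an Eisenstein polynomial, or it is defined by a monic $f\in R[X]$ whose reduction is irreducible of the form $X^p-a$.

In the second case $R_1:=R[X]/(f-\pi)$ is a discrete valuation ring with uniformizer $\pi$. Let $x\in R_1$ be the class of $X$. The polynomial $f(X+x)$ reduces to $X^p$ and has constant term $\pi$, so it is Eisenstein over $R_1$. We may therefore assume that we are in the first case.

Choose a complete extension $R'$ of $R$ with uniformizer $\pi$ and algebraically closed residue field \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. The Eisenstein polynomial stays irreducible over $R'$, so inertia still acts non-trivially on $A[\ell^n]$.
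\end{proof}

From now on $R$ is complete, with uniformizer $\pi$, and $\kappa$ is algebraically closed.

\subsection*{Topological periodic cyclic homology}
Suppose that $\kappa$ has characteristic $p$, and put $W:=W(\kappa)$. The spectra $THH$, $TC^-$ and $TP$ are understood to be $p$-completed. If $k$ has characteristic zero, let $C$ be the completion of $\bar k$ and $O:=\cO_C$. If $k$ has characteristic $p$, let $O$ be the perfection of $R$. In both cases $O$ is perfectoid. By \cite[Props.~6.2 and 6.3]{BMS2},
\begin{equation}\label{eq:coeff}
\pi_\ast TC^-(O)=\Ainf[u,v]/(uv-\xi)\,,\qquad\pi_\ast TP(O)=\Ainf[\sigma^{\pm1}]\,,
\end{equation}
where $\Ainf=W(O^\flat)$ and $\xi$ generates $\Ker(\Ainf\to O)$. The canonical map and the Frobenius satisfy $\can(u)=\xi\sigma$, $\can(v)=\sigma^{-1}$ and $\varphi(u)=\sigma$.

We call a module with circle action over a ring spectrum with circle action {\em perfect} if it lies in the thick subcategory generated by the unit. On perfect modules, the functors $(-)^{hS^1}$ and $(-)^{tS^1}$ are symmetric monoidal and commute with base change. By \cite[\S2]{AMN}, every dualizable module is perfect provided that the ring spectrum is connective and its homotopy ring is even, regular, noetherian and of finite dimension.

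\begin{lemma}\label{lem:finite}
The $THH(O)$-module $THH(\cA_O)$ is perfect. The $\Ainf$-module $M_n:=\pi_nTP(\cA_O)$ is finitely presented, and $M_n[1/p]$ is free. The map $\varphi\circ\can^{-1}$ is a semilinear bijection $M_n[1/\xi]\to M_n[1/\varphi(\xi)]$.
\end{lemma}
\begin{proof}
Regard $R$ as an $\bbS[z]$-algebra via $z\mapsto\pi$. Let $\fS:=W[[z]]$, with $\varphi(z)=z^p$, and let $E$ generate $\Ker(\fS\to R)$. Then $\pi_\ast THH(R/\bbS[z])=R[u]$, and the formulas \eqref{eq:coeff} hold for $R/\bbS[z]$ with $(\fS,E)$ in place of $(\Ainf,\xi)$. This is \cite[Prop.~11.10]{BMS2} in mixed characteristic. In characteristic $p$ it follows, with $E=p$, from the case of $\kappa$, because $R$ is relatively perfect over $\kappa[z]$.

Since $\cA$ is smooth and proper, $THH(\cA/\bbS[z])$ is dualizable, hence perfect. Consequently $TC^-(-/\bbS[z])$ and $TP(-/\bbS[z])$ are symmetric monoidal on smooth proper categories. A monoidal transformation is invertible on dualizable objects, so the linearization of the Frobenius between these two functors is invertible. The finitely generated $\fS$-modules
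$$\mathfrak N_n:=\pi_n\big(TC^-(\cA/\bbS[z])[1/u]\big)\,,\qquad\mathfrak M_n:=\pi_nTP(\cA/\bbS[z])$$
thus come with isomorphisms $\varphi^\ast\mathfrak N_n\simeq\mathfrak M_n$ and $\can\colon\mathfrak N_n[1/E]\simeq\mathfrak M_n[1/E]$.

It follows that $\mathfrak N_n[1/p]$, and hence $\mathfrak M_n[1/p]$, is free. In mixed characteristic this is \cite[Prop.~4.3]{BMS1}. In characteristic $p$, the torsion submodule of $\mathfrak N_n[1/p]$ over the principal ideal domain $\fS[1/p]$ is finite dimensional over $W[1/p]$. It is isomorphic to its pull-back by $\varphi$, whose dimension is $p$ times larger, so it vanishes.

Finally, choose compatible $p$-power roots of $\pi$ in $O$. We have $THH(O/\bbS[z^{1/p^\infty}])\simeq THH(O)$ by \cite[Prop.~11.7]{BMS2}. Hence $THH(\cA_O)$ is the base change of $THH(\cA/\bbS[z])$ along a map of cyclotomic rings $THH(R/\bbS[z])\to THH(O)$. The induced map $\fS\to\Ainf$ is flat, since it is flat modulo $p$ and $\Ainf$ is $p$-complete and $p$-torsion free. All the assertions follow by base change.
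\end{proof}

We also recall that for a quasiregular semiperfect ring $Q$, the ring $\pi_0TP(Q)$ is the Nygaard completion $\widehat A_{\crys}(Q)$ of $A_{\crys}(Q)$ \cite[Thm.~8.17]{BMS2}. The Frobenius maps the $i$-th step of the Nygaard filtration into $p^iA_{\crys}(Q)$. It therefore extends to a natural ring homomorphism
\begin{equation}\label{eq:phi}
\varphi\colon\widehat A_{\crys}(Q)\too A_{\crys}(Q)\,.
\end{equation}

\subsection*{Mixed characteristic}
Suppose that $k$ has characteristic zero and $\kappa$ has characteristic $p$. Let $G:=\mathrm{Gal}(\bar k/k)$, let $B:=B_{\crys}$ be Fontaine's period ring, and let $\mu=[\epsilon]-1\in\Ainf$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. For a dg $k$-category $\cB$ put
$$\cK_n(\cB):=\pi_nL_{K(1)}K(\cB\otimes_kC)\,.$$
The functor $\cK_\ast$ is a lax monoidal additive invariant with values in $\bbZ_p[G]$-modules. The group $\cK_2(k)=\bbZ_p(1)$ is generated by the Bott class $\beta$.

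For a curve $T$, the group $K_1(T_C)$ is divisible. Hence $\pi_1K(T_C;\bbZ_p)=T_pK_0(T_C)=T_pJ(T)$. By Thomason's theorem \cite{Thomason}, this group maps isomorphically onto $\cK_1(\perf(T))=H^1_{\text{\'et}}(T_C,\bbZ_p(1))$. The self-duality of $\perf(T)$ induces on it the Poincar\'e pairing with values in $\bbZ_p(1)$, which is perfect. Moreover, $\cK_1(u)=T_pJ(u)$ for every morphism $u$ between curves.

\begin{proposition}\label{prop:period}
For smooth proper dg $R$-categories $\cA$ there are $G$-equivariant $\bbZ_p$-linear maps
$$c\colon\cK_n(\cA_k)\too\pi_nTP(\cA_\kappa)\otimes_WB\,,$$
natural for $R$-linear functors and compatible with external products. Here $G$ acts trivially on $\pi_nTP(\cA_\kappa)$, and $W\to B$ is the usual inclusion twisted by a fixed power of Frobenius. The element $c(\beta)$ is a basis of $\pi_2TP(\kappa)\otimes_WB$.
\end{proposition}
\begin{proof}
For every dg algebra $\cB$ over $\bbZ$, the map $K(\cB)\to K(\cB[1/p])$ is a $K(1)$-equivalence. This is the height one case of the purity theorem of \cite{LMMT}; see also \cite{BCM}. Thus $\cK_n(\cA_k)=\pi_nL_{K(1)}K(\cA_O)$. The cyclotomic trace, which is multiplicative \cite{BGT}, maps this group to the equalizer of
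$$\can,\varphi\colon\pi_nL_{K(1)}TC^-(\cA_O)\too\pi_nL_{K(1)}TP(\cA_O)\,.$$
The ring spectrum $K(O;\bbZ_p)$ is $p$-completed connective complex $K$-theory, and the trace of $\beta$ is a unit multiple of $\varphi^{-1}(\mu)u$; see \cite[\S1.3]{HN}. On $K(O;\bbZ_p)$-modules, $K(1)$-localization consists of inverting $\beta$ and completing at $p$. By \eqref{eq:coeff}, it turns $\Ainf$ into $W(C^\flat)$ and inverts both $u$ and $v$. By Lemma~\ref{lem:finite} and the flatness of $\fS\to W(C^\flat)$, the above equalizer is therefore
$$\big(M_n\otimes_{\Ainf}W(C^\flat)\big)^{\varphi\circ\can^{-1}=1}\,.$$
Lemma~\ref{lem:finite} also says that $M_n$ is a Breuil--Kisin--Fargues module. For such a module, $M_n[1/\mu]$ embeds in $M_n\otimes W(C^\flat)$ and contains all the Frobenius invariants \cite[Lemma~4.26]{BMS1}. We obtain maps
\begin{equation}\label{eq:first}
\cK_n(\cA_k)\too M_n[1/\mu]\,.
\end{equation}
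They are multiplicative. They are also $G$-equivariant, because every step of their definition is functorial in the $R$-algebra $O$.

Next, let $Q:=O/\pi$. It is a quasiregular semiperfect $\kappa$-algebra on which $G$ acts $\kappa$-linearly, and $\cA\otimes_RQ=\cA_\kappa\otimes_\kappa Q$. Since $THH(\cA_\kappa)$ is perfect over $THH(\kappa)$, reduction modulo $\pi$ gives equivariant multiplicative maps
\begin{equation}\label{eq:second}
M_n\too\pi_nTP(\cA_\kappa\otimes_\kappa Q)[1/p]=\pi_nTP(\cA_\kappa)\otimes_W\widehat A_{\crys}(Q)[1/p]\,.
\end{equation}
Choose $r$ with $\pi^{p^r}\in pO$. Then $x\mapsto x^{p^r}$ is a ring homomorphism $Q\to O/p$. Together with \eqref{eq:phi}, it gives an equivariant ring homomorphism
$$\rho\colon\widehat A_{\crys}(Q)\too A_{\crys}(Q)\too A_{\crys}(O/p)\subset B\,,$$
whose restriction to $\Ainf$ is $\varphi^{r+1}$. As $\mu$ is invertible in $B$, so is $\rho(\mu)$. Hence the composition of \eqref{eq:second} with $\rho$ extends to $M_n[1/\mu]$. Define $c$ by precomposing with \eqref{eq:first}. The class $\beta$ maps to a unit multiple of $\mu\sigma$ in $\pi_2TP(O)$, which gives the last assertion.
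\end{proof}

We now prove Theorem~\ref{thm:good} in mixed characteristic. Put
$$V:=V_pJ(T)\,,\quad V':=V_pJ(T')\,,\quad D:=\pi_1TP(\cA_\kappa)\otimes_WB\,,\quad L:=\pi_2TP(\kappa)\otimes_WB\,.$$
Let $\Delta^t\colon\perf(T')\to\cA_k^\op$ be the transpose of $\Delta$. The evaluation functor $\cA\otimes_R\cA^\op\to\perf(R)$ is defined over $R$, so $c$ is compatible with the pairings that it induces. For $x\in V$ and $y\in V'$ we get
\begin{equation}\label{eq:pair}
c\big(\langle\Delta\Gamma x,y\rangle\big)=c\big(\langle\Gamma x,\Delta^ty\rangle\big)=\langle c(\Gamma x),c(\Delta^ty)\rangle\quad\text{in }L\,.
\end{equation}
The pairing on $V'$ is perfect and $c(\beta)$ is a basis of $L$. Hence $V'\otimes_{\bbQ_p}B\simeq\Hom_{\bbQ_p}(V',L)$ equivariantly. The rule $m\mapsto\langle m,c(\Delta^t(-))\rangle$ then defines an equivariant $B$-linear map
$$\theta\colon D\too V'\otimes_{\bbQ_p}B\,.$$
By \eqref{eq:pair}, $\theta(c(\Gamma x))=\Delta\Gamma x\otimes1$. So the image of $\theta$ contains $V_pA\otimes B$.

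By Poincar\'e reducibility there is an equivariant retraction $V'\to V_pA$. Thus $V_pA\otimes B$ is an equivariant quotient of $D$. Since $D$ is spanned over $B$ by $G$-invariant elements, so is $V_pA\otimes B$. This means that $V_pA$ is crystalline. Its Hodge--Tate weights are $0$ and $1$, so it comes from a $p$-divisible group over $R$ \cite[Cor.~2.2.6]{Kisin}. Therefore $A$ has good reduction.

\subsection*{Equal characteristic $p$}
Suppose that $R=\kappa[[z]]$ with $\kappa$ of characteristic $p$, and let $S$ be $R$ or $k$. Let $S^0$ be the perfection of $S$, and let $S^n$ be the tensor product of $n+1$ copies of $S^0$ over $S$. These rings are quasiregular semiperfect. The ring $S$ is noetherian and has a finite $p$-basis. By Drinfeld's theorem \cite{Drinfeld}, evaluation on the cosimplicial ring $A_{\crys}(S^\bullet)$ identifies isocrystals on $S$ with finite projective $W(S^0)[1/p]$-modules equipped with a descent datum over $A_{\crys}(S^1)[1/p]$.

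For a smooth proper dg $S$-category $\cB$, use \eqref{eq:phi} to define
$$P^n(\cB):=\pi_1TP(\cB\otimes_SS^n)\otimes_{\widehat A_{\crys}(S^n),\varphi}A_{\crys}(S^n)[1/p]\,.$$
The module $THH(\cB\otimes_SS^0)$ is perfect, the homotopy groups of $TP(\cB\otimes_SS^0)[1/p]$ are finite free, and $\varphi\circ\can^{-1}$ is bijective on them. For $S=R$ this is Lemma~\ref{lem:finite}. For $S=k$ the same proof applies directly over the perfect field $S^0$. Hence $P^0(\cB)$ is finite free, and $P^n(\cB)$ is its base change along each map $S^0\to S^n$. We obtain an $F$-isocrystal $P(\cB)$ on $S$. The construction is an additive invariant, so it is a functor on $\NChow(S)$. It commutes with restriction from $R$ to $k$.

Write $\bbD$ for the contravariant Dieudonn\'e crystal. The notation $(1)$ means that the Frobenius is divided by $p$.

\begin{lemma}\label{lem:crystal}
For every curve $T$ over $k$ there is an isomorphism of $F$-isocrystals $P(\perf(T))\simeq\bbD(J(T)^\vee)_\bbQ(1)$. Under these isomorphisms, a morphism $u$ between curves acts as $\bbD(J(u)^\vee)$.
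\end{lemma}
\begin{proof}
On the quasisyntomic site in characteristic $p$, the homotopy sheaves of $TP$ vanish in odd degrees, and $\pi_2TP=\widehat A_{\crys}\cdot\sigma$. The cohomology of the sheaf $A_{\crys}$ is crystalline cohomology; see \cite[\S8]{BMS2}. The edge map of the descent spectral sequence, followed by \eqref{eq:phi}, gives natural maps
$$\pi_1TP(T_{S^n})\too H^1(T_{S^n},\widehat A_{\crys})\too H^1_{\crys}(T_{S^n}/\bbZ_p)\qquad(S=k)\,.$$
The target is the value of the crystal $\bbD(J(T)^\vee)$ on $A_{\crys}(S^n)$. These maps are semilinear for \eqref{eq:phi}. After inverting $p$ they intertwine $\varphi\circ\can^{-1}$ with $\varphi/p$, since $\varphi(\can^{-1}\sigma)=\sigma/p$. So they define a morphism $P(\perf(T))\to\bbD(J(T)^\vee)_\bbQ(1)$.

For $n=0$ this morphism is the identification of Lemma~\ref{lem:curves} followed by the crystalline Frobenius, which is invertible and commutes with homomorphisms of abelian varieties. Both assertions can be checked for $n=0$, so they follow from Lemma~\ref{lem:curves}.
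\end{proof}

By Lemma~\ref{lem:crystal} and Poincar\'e reducibility, the image of $P(\Delta\Gamma)$ is $\bbD(A^\vee)_\bbQ(1)$, and it splits off from both $P(\perf(T))$ and $P(\perf(T'))$. As $P(\Delta\Gamma)$ factors through $P(\cA_k)$, this image is a direct summand of the restriction of $P(\cA)$ to $k$. Restriction of $F$-isocrystals from $R$ to $k$ is fully faithful by de Jong's theorem \cite[Thm.~1.1]{dJ98}. So the corresponding idempotent extends to $P(\cA)$. Consequently $\bbD(A^\vee)_\bbQ$ extends to an $F$-isocrystal on $R$.

Let $\Lambda$ be the $p$-completion of $\fS[1/z]$. The crystal $\bbD(A^\vee)$ is a finite free $\Lambda$-module $\mathfrak D$ with a connection $\nabla$, a Frobenius $F$ and a Verschiebung $pF^{-1}$. Its extension is a finite free $\fS[1/p]$-module $\mathfrak E\subset\mathfrak D[1/p]$, stable under $\nabla$ and $F$, on which the linearization of $F$ is invertible. The intersection $\mathfrak E\cap\mathfrak D$ is a finitely generated reflexive module over the two-dimensional regular local ring $\fS$. Hence it is free, and it spans $\mathfrak D$ over $\Lambda$. The Frobenius of each ring involved is finite free with basis $1,z,\dots,z^{p-1}$, so $\varphi^\ast$ commutes with this intersection. Therefore $\mathfrak E\cap\mathfrak D$ is stable under $\nabla$, $F$ and $pF^{-1}$. Its connection is topologically quasi-nilpotent because that of $\mathfrak D$ is. In other words, it is a Dieudonn\'e crystal on $R$ extending $\bbD(A^\vee)$.

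Over $R$ and over $k$, the functor $\bbD$ is an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals \cite[Main Thm.~1]{dJ95}. Hence $A^\vee[p^\infty]$ extends to $R$. So $A^\vee$, and thus $A$, has good reduction.

\subsection*{Equal characteristic zero}
Suppose that $R=\kappa[[z]]$ with $\kappa$ of characteristic zero, and fix a prime $\ell$. By N\'eron--Popescu desingularization \cite{Popescu}, $R$ is a filtered colimit of smooth $\bbZ[1/\ell][z]$-algebras. By To\"en's theorem \cite{Toen}, $\cA$ descends to a smooth proper dg algebra over one of them, say $S$. Since $K_0$ commutes with filtered colimits, we may enlarge $S$ so that $T$, $T'$, $\Gamma$ and $\Delta$ descend to $S[1/z]$. The image of $T_\ell J(\Delta\Gamma)$ is then a lisse sheaf $\mathbb L$ on $\mathrm{Spec}\,S[1/z]$. Its fibre over any field is a lattice in the rational Tate module of the image of $J(\Delta\Gamma)$ over that field.

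Let $Z$ be the component of the divisor $z=0$ which contains the image of the closed point of $\mathrm{Spec}\,R$. It is smooth over $\bbZ$. Its generic point has characteristic zero, so $\mathbb L$ is tamely ramified along $Z$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, the Galois cover trivializing $\mathbb L/\ell^m$ is, \'etale locally along $Z$, a disjoint union of covers obtained by adjoining $z^{1/e}$. The integer $e$ is constant along $Z$.

Choose an $\overline{\mathbb F}_p$-point of $Z$, for some prime $p$. As $S$ is smooth over $\bbZ[z]$, this point lifts to a homomorphism $S\to W(\overline{\mathbb F}_p)$ with $z\mapsto p$. By the mixed characteristic case, the pull-back of $\mathbb L$ along this homomorphism is unramified. Hence $e=1$ for every $m$. It follows that inertia acts trivially on $T_\ell A$. This completes the proof of Theorem~\ref{thm:good}.

\section{Proof of Theorem \ref{thm:main}}
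{\bf Item (i)} Over $k$, the functor is given by Proposition~\ref{prop:key}. Let $N\in\NChow(R)$, and write it as a summand of a smooth proper dg $R$-algebra $\cA$. The variety $\J(N_k)$ is the image of $J(\Delta_0\Gamma_0)$, and $\Delta_0\Gamma_0$ factors through $\cA_k$. By Theorem~\ref{thm:good}, $\J(N_k)$ has good reduction at every maximal ideal of $R$. Its N\'eron model is therefore an abelian scheme \cite[\S1.4]{BLR}, which we call $\J(N)$. By the N\'eron mapping property, $N\mapsto\J(N)$ is an additive functor.

Now let $k$ have characteristic zero. By construction \cite[\S4]{MT}, $\J^{MT}(N)$ corresponds to a summand $\tau(N)$ of the numerical motive of $N$, and $\tau(N)$ is also a summand of the numerical motive of a curve $T$. On curves, $\J^{MT}$ is the functor $J$. The two composites $\perf(T)\to\tau(N)\to N$ and $N\to\tau(N)\to\perf(T)$ lift to $\NChow(k)_\bbQ$. After clearing denominators, we get morphisms $\Gamma$ and $\Delta$ such that $\J^{MT}(\Gamma)$ is an epimorphism and $\J^{MT}(\Delta)$ is a monomorphism. Lemma~\ref{lem:unique} identifies $\J^{MT}$ with $\J$. This identification extends to the idempotent completion $\NChow(k)_\bbQ$.

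\smallskip
{\bf Item (ii)} Transposition is a bijection between the morphisms $N\to\perf(T')$ and the morphisms $\perf(T')\to N^\vee$. Hence
$$H^-_{\curv}(N^\vee)^\perp=\textstyle\bigcap_\Delta\Ker H^-(\Delta)\,.$$
Since $H^-(N)$ is finite dimensional, we may enlarge the morphisms $\Gamma_0$ and $\Delta_0$ of Proposition~\ref{prop:key} so that
$$\im H^-(\Gamma_0)=H^-_{\curv}(N)\,,\qquad\Ker H^-(\Delta_0)=H^-_{\curv}(N^\vee)^\perp\,.$$
By Lemma~\ref{lem:curves} and the exactness of $H_1$, we have $H_1(\J(N))=\im H^-(\Delta_0\Gamma_0)$. Let $q_N$ be the restriction of $H^-(\Delta_0)$ to $H^-_{\curv}(N)$. It is surjective and has the stated kernel. It satisfies
\begin{equation}\label{eq:q}
q_N\circ H^-(\Gamma)=H_1(\J(\Gamma))\qquad\text{for all }\Gamma\,,
\end{equation}
which characterizes it and shows that it is natural.

Choose an idempotent $e\in\End(J(T_0))_\bbQ$ whose image is mapped isomorphically onto $\J(N)$ in $\Ab(k)_\bbQ$. By \eqref{eq:q}, we can take for $\Gamma_N$ a non-zero integral multiple of $\Gamma_0\tilde e$.

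\smallskip
{\bf Item (iii)} Traces in $\NChow(k)_\bbQ$ are supertraces on $H^\pm$. By Lemma~\ref{lem:curves}, for $u\colon\perf(T)\to\perf(T')$ and $f\in\Hom(J(T'),J(T))_\bbQ$ we therefore have
\begin{equation}\label{eq:trace}
\tr(\tilde fu)=\tr(u\tilde f)=-\tr H_1(f\circ J(u))\,.
\end{equation}

Suppose that $q_N$ is injective and that $\Gamma$ is numerically trivial. If $J(\Delta_0\Gamma)$ were non-zero, semi-simplicity would give an $f$ such that $f\circ J(\Delta_0\Gamma)$ is a non-zero idempotent. Then $\tr(\tilde f\Delta_0\Gamma)\neq0$ by \eqref{eq:trace}, a contradiction. Hence $\J(\Gamma)=0$, and \eqref{eq:q} gives $H^-(\Gamma)=0$.

Conversely, suppose that $H^-$ kills the numerically trivial morphisms from curves to $N$. Let $x=H^-(\Gamma_0)(y)$ lie in $\Ker q_N$. Choose an idempotent $e\in\End(J(T_0))_\bbQ$ whose image is the kernel of $\J(\Gamma_0)$ in $\Ab(k)_\bbQ$. By \eqref{eq:q}, $y$ is fixed by $H_1(e)$. By \eqref{eq:trace}, $\Gamma_0\tilde e$ is numerically trivial. Thus $x=H^-(\Gamma_0\tilde e)(y)=0$.

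Since $\perf(T)$ is self-dual, $D_{NC}(\perf(T)\otimes N)$ says that $H^\pm$ kills the numerically trivial morphisms $\perf(T)\to N$. This gives the second assertion. For the third, let $x\colon{\bf 1}\to N$ be numerically trivial. Then so is $x\otimes\id\colon\perf(E)\to N\otimes\perf(E)$. If $q_{N\otimes\perf(E)}$ is invertible, we get $H^+(x)\otimes\id_{H_1(E)}=0$, and so $H^+(x)=0$.

\smallskip
{\bf Item (iv)} We first fix the definitions. A {\em family} is a class $\Xi\in K_0(\perf(S)\otimes N_{\bar k})$, with $S$ a connected smooth projective $\bar k$-variety. The group $K_0(N_{\bar k})_{\alg}$ is generated by the differences $\Xi_s-\Xi_{s_0}$ between members of a family. A homomorphism $\phi$ from this group to the points of an abelian variety is {\em regular} if $s\mapsto\phi(\Xi_s-\Xi_{s_0})$ is a morphism for every family.

A curve over $\bar k$, together with a morphism to or from $N_{\bar k}$, is defined over a finite extension $k'$ of $k$. As $k$ is perfect, a curve over $k'$ is also a curve over $k$. So every such morphism is a component of the base change of a morphism defined over $k$. Moreover, any two points of $S$ lie on the image of a connected curve. It follows that $K_0(N_{\bar k})_{\alg}$ is the union of the groups $\Gamma(J(T)(\bar k))$, with $T$ and $\Gamma$ defined over $k$.

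For $x=\Gamma(y)$ we have $\Delta_0(x)=\J(\Delta_0)(\J(\Gamma)(y))$. Since $\J(\Delta_0)$ is a closed immersion, there is a unique homomorphism $AJ$ with $\J(\Delta_0)\circ AJ=\Delta_0$. It satisfies $AJ(\Gamma(y))=\J(\Gamma)(y)$. Hence it is natural, Galois-equivariant and surjective. We have $\Delta(x)=\J(\Delta)(AJ(x))$ for every $\Delta$, which gives the description of the kernel.

Finally, given a family $\Xi$, the map $s\mapsto\Delta_0(\Xi_s-\Xi_{s_0})$ is the morphism $S\to J(T_0')_{\bar k}$ defined by the line bundle $\det(\Delta_0\Xi)$ on $S\times T'_{0,\bar k}$. It takes values in $\J(N)_{\bar k}$ and $S$ is reduced, so $AJ$ is regular. This concludes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put $A:=\Pic^0(X)_{\mathrm{red}}$. By \cite[\S4]{Scholl}, the motive $h(A)$ from the proof of Lemma~\ref{lem:curves} is a rational summand both of $\perf(X)$ and of a curve. Hence $A$ is an isogeny factor of $\J(\perf(X))$. Under the hypothesis of (i), it is then an isogeny factor of the generic fibre of an abelian scheme, so it has good reduction. Conversely, an abelian scheme $\mathfrak A$ over $R$ gives the smooth proper dg $R$-category $\perf(\mathfrak A)$. This proves (i).

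There is no non-zero abelian scheme over $\bbZ$, by the theorem of Abrashkin and Fontaine \cite{Fontaine}. This gives (ii). In (iii) we have $2\dim\J(N_k)\leq n$ by Theorem~\ref{thm:main}(ii). The claim follows from Faltings' finiteness theorem \cite{Faltings}, in the unpolarized form of \cite{Zarhin}.
\end{proof}

\begin{remark}\label{rk:higher}
Let $R$ be a regular noetherian domain of any dimension and $N\in\NChow(R)$. By Theorem~\ref{thm:good}, $\J(N_k)$ extends to an abelian scheme over an open subset of $\mathrm{Spec}\,R$ whose complement has codimension at least two. Such an abelian scheme extends to all of $\mathrm{Spec}\,R$ if $R$ contains $\bbQ$ \cite{Grothendieck}, and also if $R$ is smooth over $\bbZ$ \cite{VZ}. Over a normal noetherian domain, homomorphisms of abelian schemes extend uniquely from the generic fibre. So Theorem~\ref{thm:main}(i) holds for these two classes of rings as well.
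\end{remark}

\section{Proof of Theorem \ref{thm:main2}}
We use Betti cohomology and omit Tate twists. By \eqref{eq:GRR}, a morphism $\Gamma\colon\perf(T)\to\perf(X)$ has components in $CH^{i+1}(T\times X)_\bbQ$. Likewise, a morphism $\Delta\colon\perf(X)\to\perf(T')$ has components in $CH^{d-i}(X\times T')_\bbQ$. These components induce morphisms of Hodge structures
$$H^1(T)\stackrel{\Gamma_\ast}{\too}\bigoplus_{i=0}^{d-1}H^{2i+1}(X)\stackrel{\Delta_\ast}{\too}H^1(T')\,.$$
The composite is the map induced by $J(\Delta\Gamma)$ on rational homology.

The components can be prescribed independently, up to a common multiple. So we may enlarge the morphisms $\Gamma_0$ and $\Delta_0$ of Proposition~\ref{prop:key} until
$$\im(\Gamma_0)_\ast=\bigoplus_iNH^{2i+1}(X)\,,\qquad\Ker(\Delta_0)_\ast=\bigoplus_iNH^{2d-2i-1}(X)^\perp\,.$$
For the second equality, note that a correspondence $H^{2i+1}(X)\to H^1(T')$ is adjoint, under Poincar\'e duality, to its transpose $H^1(T')\to H^{2d-2i-1}(X)$. The rational homology of $\J(\perf(X))=\im J(\Delta_0\Gamma_0)$ is therefore the Hodge structure
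$$\bigoplus_{i=0}^{d-1}NH^{2i+1}(X)\big/\big(NH^{2i+1}(X)\cap NH^{2d-2i-1}(X)^\perp\big)\,.$$
This is the rational homology of $\prod_iJ^a_i(X)/K_i$, which proves the first assertion.

Comparing dimensions, $\J(\perf(X))$ is isogenous to $\prod_iJ^a_i(X)$ if and only if every $K_i$ vanishes. The right kernel of the $i$-th pairing \eqref{eq:pairing} is the left kernel of the $(d-1-i)$-th one. So all the $K_i$ vanish exactly when all the pairings are non-degenerate.

\end{document}
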